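# The Bounded Wandering Domains of the Eremenko–Lyubich Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which bounded domains are wandering domains of entire functions with a bounded set of singular values: they are exactly the Carathéodory domains. More precisely, every full compact set, Lakes of Wada included, wanders under an entire function of any prescribed finite order $\rho$. When $\rho\ge\frac12$, the singular values of this function form a bounded set with at most one accumulation point. The range of shapes, the bound on the order and the size of the singular set are all optimal. The construction uses no quasiconformal maps.

## 1. Introduction

Let $f$ be a transcendental entire function, with iterates $f^n$, Fatou set $F(f)$ and Julia set $J(f)$. A component of $F(f)$ is a *wandering domain* if its forward images are pairwise disjoint. It is *escaping* if the iterates tend to infinity on it, and *oscillating* if they have both finite and infinite limit functions. It was recently proved that there is no third possibility [DPU26, PRW26].

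Two quantities measure how far $f$ is from being a polynomial. One is its *order*,
$$\rho(f)=\limsup_{r\to\infty}\frac{\log\log M_f(r)}{\log r},\qquad M_f(r)=\max_{|z|=r}|f(z)|.$$
The other is its *singular set* $S(f)$, the closure of the set of critical and finite asymptotic values. If $S(f)$ is finite, then Sullivan's theorem [Su85] persists and there are no wandering domains [EL92, GK86]. The functions with bounded $S(f)$ form the *Eremenko–Lyubich class* $\mathcal B$. They have no escaping Fatou components [EL92]. They are bounded on a curve to infinity, so by Wiman's theorem their order is at least $\frac12$.

Bishop [Bi15] found the first wandering domain in class $\mathcal B$. Fagella, Jarque and Lazebnik [FJL19] obtained one on which the iterates are univalent, and Martí-Pete and Shishikura [MS20] gave examples of order $p/2$ for each $p\in\mathbb N$. These constructions are quasiconformal, and they do not allow one to choose the domain.

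Approximation theory does allow this. Call a compact set *full* if its complement is connected. Boc Thaler [BT21] realised as a wandering domain every bounded regular domain with full closure. Martí-Pete, Rempe and Waterman [MRW25] realised the interior components of an arbitrary full compact set. Their methods give no bound on the order or on the singular set. Glücksam and Pardo-Simón [GP25] then prescribed the order in $(0,1)$ for domains with analytic boundary, still without control of the singular set.

We prescribe the shape and the order, and control the singular set, all at once.

**Theorem 1.1.** *Let $K\subset\mathbb C$ be a non-empty full compact set and let $\rho\in[0,\infty)$. There is a transcendental entire function $f$ of order $\rho$ with the following properties.*

1. *$\partial K\subset J(f)$, and every component of $\operatorname{int}K$ is an oscillating wandering domain of $f$.*
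2. *Every iterate of $f$ is injective on $K$, and the sets $f^n(K)$, $n\ge0$, are pairwise disjoint.*
3. *If $\rho\ge\frac12$, then $f\in\mathcal B$ and $\log M_f(r)\asymp r^\rho$. Moreover, $S(f)$ has no accumulation point other than one repelling fixed point of $f$.*

A *Carathéodory domain* is a component of the interior of a full compact set. Equivalently, it is a bounded simply connected domain $U$ such that $\partial U$ is also the boundary of the unbounded component of $\mathbb C\setminus\overline U$. A question going back to [BT21] and [MRW25] asks whether these are the only bounded simply connected Fatou components. In class $\mathcal B$ we obtain a complete classification.

**Theorem 1.2.** *For a bounded domain $U\subset\mathbb C$, the following are equivalent.*

- (a) *$U$ is a Fatou component of some function in $\mathcal B$.*
- (b) *$U$ is a Carathéodory domain.*
- (c) *For every $\rho\in[\frac12,\infty)$, $U$ is a wandering domain of a function in $\mathcal B$ of order $\rho$.*

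The implication (a)$\Rightarrow$(b) is elementary and may be known to experts. The substance is (b)$\Rightarrow$(c).

Theorem 1.1 is thus sharp in three ways. No further bounded domain occurs in class $\mathcal B$. No smaller order occurs in class $\mathcal B$. And the singular set cannot be finite once $K$ has interior points.

To our knowledge, no wandering domain of prescribed shape was previously known in class $\mathcal B$, not even a round disk. Nor do we know of earlier examples in $\mathcal B$ whose order is finite and not a multiple of $\frac12$. For $0<\rho<1$, Theorem 1.1 contains the main theorem of [GP25] and removes its hypothesis on the boundary, although our domains oscillate while theirs escape.

Applying Theorem 1.1 to a filled Lakes of Wada continuum, or to a closed Jordan domain, gives the following.

**Corollary 1.3.** *There is a function $f\in\mathcal B$ of order $\frac12$ with infinitely many bounded wandering domains that have disjoint orbits and one common boundary. Every Jordan curve, whether analytic or of positive area, bounds a wandering domain of a function in $\mathcal B$ of order $\frac12$.*

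For unbounded shapes and for prescribed dynamics outside class $\mathcal B$, see [Uč26] and [EMR26]. We do not treat those problems here.

The proof starts from an explicit product $E$ with a repelling fixed point at $0$ and zeros $c_k\to\infty$ of high multiplicity. A small copy of $K$ near $c_k$ is sent very close to $0$, drifts away from $0$, and lands near $c_{k+1}$. This type of itinerary is familiar from [EL87, Bi15, MS20]. We also borrow from [BT21, MRW25] the idea of cutting out $K$ by finite sets that accumulate on $\partial K$ and have a different fate.

The new ingredient is the way $E$ is modified. We multiply it by $1+\varepsilon$, where $\varepsilon$ is a sum of rational functions whose poles are cancelled by the multiple zeros. Near $c_k$, this lets us prescribe the passage to $c_{k+1}$ to be almost any polynomial, after rescaling. The stay near $0$ expands so strongly that the modification needed is extremely small. As a result, neither the order nor the boundedness of the singular set is affected.

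**Structure of the article.** Section 2 proves the necessary condition on the shape and introduces $E$. Section 3 contains two local lemmas, one for modifying $E$ near a zero and one for the orbits leaving $0$. Section 4 builds an entire function from an arbitrary sequence of polynomials. Section 5 chooses the polynomials and proves the theorems.

## 2. Preliminaries

### 2.1. Notation

- $\mathbb D$ is the unit disk, and $B(z,r)$ is the open disk of centre $z$ and radius $r$.
- For a compact set $X$, $\operatorname{fill}(X)$ is the complement of the unbounded component of $\mathbb C\setminus X$.
- From §2.3 on, $\rho$ is fixed. The letter $C$ and the constants in $O(\cdot)$ depend only on $\rho$. The symbol $o(1)$ refers to $k\to\infty$, uniformly in all other choices.
- The index $k$ is at least $k_0$, an integer that depends only on $\rho$ and is enlarged finitely many times.

We use the following classical facts.

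- *Blowing-up* (see [Be93]). If an open set $V$ meets $J(f)$, and a compact set $X$ avoids the at most one exceptional point of $f$, then $X\subset f^n(V)$ for all large $n$.
- *Denjoy–Carleman–Ahlfors.* An entire function of finite order has finitely many finite asymptotic values.
- *Products with negative zeros* [Le96, Lecture 12]. Suppose that a canonical product has only negative zeros, with counting function $n(x)\sim\Delta x^\sigma$, where $\Delta>0$ and $0<\sigma<1$. Then its indicator is $\pi\Delta\cos(\sigma\theta)/\sin(\pi\sigma)$ for $|\theta|\le\pi$. In particular, it is bounded on the negative axis if $\sigma>\frac12$.

### 2.2. The necessary condition

**Proposition 2.1.** *Let $U$ be a bounded Fatou component of a transcendental entire function $f$. Then either $U$ is a Carathéodory domain, or $f^n\to\infty$ uniformly on $U$.*

*Proof.* Let $U_n=f^n(U)$ and $X_n=\operatorname{fill}(\overline{U_n})$. Since $U$ is bounded, $\partial U_n\subset f^n(\partial U)\subset J(f)$, and so $\partial X_n\subset J(f)$. If $\operatorname{int}X_0\subset F(f)$, then $U$ is a component of $\operatorname{int}X_0$, and we are done.

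Otherwise $\operatorname{int}X_0$ meets $J(f)$. As $f^n$ is open, $f^n(X_0)\subset X_n$. By the blowing-up property, any given disk is contained in $X_n$ for all large $n$.

Fix $R>0$, and choose $n$ with $B(0,R)\subset X_n$. For all large $m$ we have $X_m\not\subset X_n$, and hence $U_m\not\subset X_n$. The connected set $U_m\subset F(f)$ does not meet $\partial X_n$. It is therefore disjoint from $X_n$, and so from $B(0,R)$. ∎

### 2.3. The base function

Put $q=\lfloor\rho\rfloor+1$ and $\sigma=\rho/q\in[0,1)$. Note that $\sigma\ge\frac12$ if and only if $\rho\ge\frac12$. Throughout, $u=z^q$. Define
$$G(u)=\prod_{l\ge1}\Big(1+\frac u{l^2}\Big)^{\mu_l},\qquad E(z)=4z\,G(z^q),$$
with the following multiplicities.

- If $\sigma<\frac12$, let $\mu_{2^k}=k^4+\lfloor4^{k\sigma}\rfloor$ for $k\ge0$, and let $\mu_l=0$ for all other $l$.
- If $\sigma\ge\frac12$, let $\mu_l=\nu_l+\sum_{j\ge0,\ 2^j\mid l}(j+2)^4$. Here $\nu_l=0$ if $\sigma=\frac12$, and $\nu_l=\lfloor l^{2\sigma-1}\rfloor$ if $\sigma>\frac12$.

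In all cases
$$\mu_1\ge1,\qquad \sum_l\frac{\mu_l}{l^2}<\infty,\qquad m_k:=\mu_{2^k}\ge k^4.$$
The zeros of $G$ have exponent of convergence $\sigma$. When $\sigma\ge\frac12$, their counting function is $\asymp x^\sigma$. Hence $E$ is transcendental of order $\rho$, and $\log M_E(r)\asymp r^\rho$ when $\rho\ge\frac12$.

The point $c_k=4^{k/q}e^{i\pi/q}$ is a zero of $E$ of multiplicity $m_k$. Near it we use the coordinate $\zeta$ given by
$$r_k=e^{-k^3},\qquad z=\gamma_k(\zeta):=c_k\big(1-4^{-k}r_k\zeta\big)^{1/q},\qquad\text{so that}\quad u=-4^k+r_k\zeta .$$

**Lemma 2.2.** *The function $E$ has the following properties.*

- $(E_1)$ *If $\rho\ge\frac12$, then $x\,G(-x)\to0$ as $x\to+\infty$.*
- $(E_2)$ *There are numbers $b_k$ with $0<|b_k|\le e^{-km_k}$ such that*
$$E(\gamma_k(\zeta))=b_k\zeta^{m_k}(1+o(1))\qquad\text{for }|\zeta|\le7.$$
- $(E_3)$ *If $\rho\ge\frac12$, then $E(z)\to0$ as $z\to\infty$ within the set $\{|zE'(z)|\le\frac14|E(z)|\}$.*

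*Proof.* Let $s(u)=\prod_l(1+u/l^2)=\sinh(\pi\sqrt u)/(\pi\sqrt u)$. For $\sigma\ge\frac12$,
$$G(u)=\prod_{l\ge1}\Big(1+\frac u{l^2}\Big)^{\nu_l}\cdot\prod_{j\ge0}s(4^{-j}u)^{(j+2)^4}.$$
The first product is bounded on the negative axis, by §2.1. Since $|s(-x)|\le\min\{1,x^{-1/2}\}$, the second is $O(x^{-8})$ at $u=-x$. This proves $(E_1)$.

For $(E_2)$, write $G(u)=(u+4^k)^{m_k}G_k(u)$. If $|u+4^k|\le1$, then
$$\Big|\frac{G_k'(u)}{G_k(u)}\Big|\le\sum_{l\le2^{k+1}}\mu_l+2\sum_{l>2^{k+1}}\frac{\mu_l}{l^2}\le C4^k .$$
Thus $G_k(u)=G_k(-4^k)(1+o(1))$ for $|u+4^k|\le e^{-k^2}$. This gives the asymptotic formula, with $b_k=4c_kG_k(-4^k)r_k^{m_k}$.

To bound $b_k$, let $x=4^k-e^{-k^2}$. We claim that $\log|G(-x)|\le Ck^2m_k$. For $\sigma\ge\frac12$ this follows from $(E_1)$. For $\sigma<\frac12$, the factors with $l\ge2^k$ have modulus less than $1$, and each of the $k$ others has modulus at most $4^{km_k}$. Consequently
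$$\log|b_k|\le Ck+m_k(Ck^2-k^3)\le-km_k .$$

For $(E_3)$, let $H(u)=uG(u)^q$. Denote its zeros, repeated according to multiplicity, by $-x_j\le0$. Then $E(z)^q=4^qH(u)$, and
$$\frac{zE'(z)}{E(z)}=\frac{uH'(u)}{H(u)}=\sum_j\frac u{u+x_j}.\tag{2.1}$$
Suppose that $E(z)\ne0$ and that (2.1) has modulus at most $\frac14$. The real part of (2.1) is at least $1$ when $\operatorname{Re}u\ge0$, so $u=-x+iy$ with $x>0$. Put $t_j=y^2/|u+x_j|^2$. Then
$$\sum_jt_j=\Big|y\operatorname{Im}\frac{H'(u)}{H(u)}\Big|\le\frac14,\qquad\text{so}\qquad |H(u)|^2=\frac{|H(-x)|^2}{\prod_j(1-t_j)}\le\frac43|H(-x)|^2 .$$
The zero at the origin gives $y^2\le\frac14|u|^2$. Hence $x\to\infty$ as $u\to\infty$, and $H(-x)\to0$ by $(E_1)$. ∎

## 3. Local modifications of the base function

Let
$$D_k=B(-4^k,7r_k),\qquad \eta_k=e^{-k^4/2},\qquad a_k=|b_k|\,3^{m_k}<1.$$
We take $k_0\ge7$ so large that $\sum_{k\ge k_0}\eta_k\le1/(100q)$.

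A *$k$-correction* is a rational function $\varepsilon_k$ that has no pole other than $-4^k$, has a pole of order at most $m_k$ there, and satisfies
$$|\varepsilon_k(u)|+|u\varepsilon_k'(u)|\le\eta_k\min\{1,|u|\}\qquad\text{for }u\notin D_k.\tag{3.1}$$
The zero function is allowed. We call $f$ *admissible* if
$$f(z)=E(z)\big(1+\varepsilon(z^q)\big),\qquad\varepsilon=\sum_{k\ge k_0}\varepsilon_k,$$
where each $\varepsilon_k$ is a $k$-correction.

Each product $G\varepsilon_k$ is entire, and by (3.1) the series converges locally uniformly. So an admissible function is entire. It satisfies
$$f(0)=0,\qquad f'(0)=4,\qquad |f(z)|\le C|z|\ \text{ on }\overline{\mathbb D},\qquad f(\omega z)=\omega f(z)\ \text{ if }\omega^q=1 .$$
Also $|f/E-1|\le\frac1{100}$ whenever $z^q\notin\bigcup_kD_k$. Hence $f$ is transcendental of order $\rho$, and $\log M_f(r)\asymp r^\rho$ if $\rho\ge\frac12$.

The first lemma inserts a prescribed small function near $c_k$.

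**Lemma 3.1 (Insertion).** *Let $h$ be holomorphic on $\{|\zeta|\le7\}$ with $|h|\le2a_k$. There is a $k$-correction $\varepsilon_k$ such that, for $z=\gamma_k(\zeta)$ and $|\zeta|\le7$,*
$$E(z)\,\varepsilon_k(z^q)=h(\zeta)+O(2^{-m_k})\,E(z).$$

*Proof.* Consider
$$A(u)=\frac{h(\zeta)}{u\,E(\gamma_k(\zeta))},\qquad u=-4^k+r_k\zeta .$$
By $(E_2)$, its only possible pole in $\overline{D_k}$ is at $-4^k$, of order at most $m_k$. Moreover, $|A|\le C4^{-k}2^{-m_k}$ for $6\le|\zeta|\le7$. Let $\Pi$ be the principal part of $A$ at $-4^k$, and define $\varepsilon_k(u)=u\,\Pi(u)$.

Cauchy's formula on the circle $|\zeta|=6$ gives, for $u\notin D_k$,
$$|\Pi(u)|\le\frac{C4^{-k}2^{-m_k}r_k}{|u+4^k|},\qquad|\Pi'(u)|\le\frac{C4^{-k}2^{-m_k}r_k}{|u+4^k|^2}.$$
For such $u$ we also have $|u|/|u+4^k|\le4^kr_k^{-1}\min\{1,|u|\}$. The left-hand side of (3.1) is therefore at most $C\,2^{-m_k}4^kr_k^{-1}\min\{1,|u|\}$. Since $m_k\ge k^4$ and $\log2>\frac12$, (3.1) holds for large $k$.

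Finally, $u(A-\Pi)$ is holomorphic on $\overline{D_k}$ and is $O(2^{-m_k})$ on its boundary. The maximum principle gives the required formula. ∎

The second lemma finds orbits from a neighbourhood of $0$ to $c_{k+1}$, and shows that later corrections hardly move them. Let
$$\Sigma=\{z\ne0:|\arg z|\le2\pi/(3q)\}.$$

**Lemma 3.2 (Outward orbits).** *Let $f$ be admissible and $k\ge k_0$. There are an integer $\ell\ge1$, a point $\alpha$, and a holomorphic function $\psi$ on $\{|\xi|\le k\}$ with the following properties.*

- $(O_1)$ *$a_k/C\le|\alpha|\le a_k$, and $\psi(\xi)=\alpha(1+o(1))$.*
- $(O_2)$ *Let $\tilde f$ be admissible, with the same $j$-corrections as $f$ for all $j<k$. Let $z=\psi(\xi)(1+t)$, where $|\xi|\le k$ and $|t|\le e^{-k^4/3}$. Then $\tilde f^{\,i}(z)\in\Sigma$ for $0\le i<\ell$, and*
$$\tilde f^{\,\ell}(z)=\gamma_{k+1}(\tilde\xi)\qquad\text{with }|\tilde\xi-\xi|\le2^{-k}.$$

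*Proof.* **The logarithmic lift.** On the strip $|\operatorname{Im}w|\le2\pi/(3q)$ write $u=e^{qw}$, and define
$$\Phi(w)=w+\log4+\sum_l\mu_l\log\Big(1+\frac u{l^2}\Big)+\log(1+\varepsilon(u)),$$
using principal branches. Then $e^{\Phi(w)}=f(e^w)$. Since $|u+l^2|\ge l^2/2$ on this strip,
$$\Phi'(w)=1+q\sum_l\frac{\mu_lu}{u+l^2}+\frac{q\,u\varepsilon'(u)}{1+\varepsilon(u)},\qquad|\Phi'(w)|\le1+C|u|.\tag{3.2}$$

On the narrower strip $T=\{|\operatorname{Im}w|\le\pi/(2q)\}$ we have $\operatorname{Re}u\ge0$. There $\operatorname{Re}\Phi'\ge\frac12$, so $\Phi$ is injective on the convex set $T$. Also
$$\operatorname{Re}\Phi(w)\ge\operatorname{Re}w+1\qquad(w\in T),\tag{3.3}$$
and $\Phi(w)-w\to\log4$ as $\operatorname{Re}w\to-\infty$. In particular, $\Phi$ is proper on $T$.

On the upper edge of $T$ we have $u=i|u|$, and so
$$\operatorname{Im}\Phi(w)\ge\frac\pi{2q}+\sum_l\mu_l\arctan\frac{|u|}{l^2}-\frac1{50}\min\{1,|u|\}.$$
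The right-hand side exceeds $\pi/(2q)$, because $\mu_1\ge1$, and it tends to infinity with $|u|$. The symmetric estimate holds on the lower edge. Hence there is $x_0$, independent of $f$, such that $\Phi(\partial T)$ is disjoint from
$$T'=T\cup\{\operatorname{Re}w\ge x_0,\ |\operatorname{Im}w|\le2\pi\}.$$
The set $T'$ is connected and meets $\Phi(T)$. By properness, $T'\subset\Phi(\operatorname{int}T)$. We obtain a holomorphic inverse branch $\Psi\colon T'\to T$ of $\Phi$, which can be iterated.

**The choice of $\ell$.** Let $w_k=\frac1q\big((k+1)\log4+i\pi\big)$, so that $e^{w_k}=c_{k+1}$. For large $k$ we have $B(w_k,1)\subset T'$. By (3.3), $\operatorname{Re}\Psi^\ell(w_k)\to-\infty$ as $\ell\to\infty$.

Let $\ell\ge1$ be the least integer for which $\alpha=\exp\Psi^\ell(w_k)$ satisfies $|\alpha|\le a_k$. Then $a_k<|f(\alpha)|\le C|\alpha|$. Define
$$\psi(\xi)=\exp\Psi^\ell\big(\log\gamma_{k+1}(\xi)\big),$$
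where $\log\gamma_{k+1}(\xi)=w_k+o(1)$ for $|\xi|\le k$. The function $\Psi^\ell$ has imaginary part bounded by $\pi/2$ on $B(w_k,1)$. Its derivative is therefore at most $C$ on $B(w_k,\frac12)$, whatever the value of $\ell$. This proves $(O_1)$.

**Stability.** Let $\tilde\Phi$ be the lift of $\tilde f$. By (3.1),
$$|\tilde\Phi(w)-\Phi(w)|\le C\eta_k\min\{1,|u|\}.$$
Put $v_i=\Psi^{\ell-i}(\log\gamma_{k+1}(\xi))$ and $u_i=e^{qv_i}$ for $0\le i\le\ell$. By (3.3), $|u_i|\le C4^ke^{-(\ell-i)}$. Consequently, and independently of $\ell$,
$$\sum_{i<\ell}\min\{1,|u_i|\}\le Ck,\qquad\prod_{i<\ell}(1+C|u_i|)\le e^{Ck^2}.\tag{3.4}$$

Let $\tilde v_0=v_0+\log(1+t)$, $\tilde v_{i+1}=\tilde\Phi(\tilde v_i)$ and $d_i=|\tilde v_i-v_i|$. If $i<\ell$ and $d_i\le\pi/(6q)$, then $\tilde v_i$ lies in the wider strip, and (3.2) gives
$$d_{i+1}\le(1+C|u_i|)\,d_i+C\eta_k\min\{1,|u_i|\}.$$
By induction and (3.4), $d_i\le e^{Ck^2-k^4/3}$ for all $i\le\ell$, provided that $k_0$ is large. In particular $\tilde f^{\,i}(z)\in\Sigma$ for $i<\ell$. Passing from $w$ to the coordinate $\xi$ multiplies the error $d_\ell$ by at most $C4^k/r_{k+1}=e^{O(k^3)}$. This proves $(O_2)$. ∎

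## 4. Constructing a sequence of entire functions

We call a sequence of polynomials $(p_k)_{k\ge k_0}$ *permitted* if $|p_k(\zeta)|\le k$ for $|\zeta|\le7$. The identity may occur at any position. Any other polynomial may occur at all sufficiently late positions.

**Theorem 4.1.** *To every permitted sequence one can associate an admissible function $f$, with corrections $\varepsilon_k$, and integers $\ell_k\ge1$, such that the following hold.*

- $(S_a)$ *The correction $\varepsilon_k$ and the integer $\ell_k$ depend only on $p_{k_0},\dots,p_k$.*
- $(S_b)$ *The transition map*
$$g_k=\gamma_{k+1}^{-1}\circ f^{\ell_k+1}\circ\gamma_k$$
*is defined for $|\zeta|\le2$, and $|g_k-p_k|\le2^{-k}$ there. For such $\zeta$, the points $f^i(\gamma_k(\zeta))$ with $1\le i\le\ell_k$ lie in $\Sigma$.*
- $(S_c)$ *$f(\gamma_k(\zeta))=o(1)$ for $|\zeta|\le7$.*
- $(S_d)$ *There are points $\zeta_k=3+o(1)$ with $f(\gamma_k(\zeta_k))=0$.*
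- $(S_e)$ *If $\rho\ge\frac12$, then $S(f)$ is bounded and has no accumulation point other than $0$.*

*Proof.* **The recursion.** Let $f_{k_0-1}=E$. Given $f_{k-1}$, let $\ell_k$, $\alpha_k$ and $\psi_k$ be provided by Lemma 3.2 for this function. Our model map near $c_k$ is
$$h_k=\psi_k\circ p_k .$$
By $(O_1)$, $h_k=\alpha_k(1+o(1))$ for $|\zeta|\le7$, so Lemma 3.1 applies to $h_k$ and yields a $k$-correction $\varepsilon_k$. Put
$$f_k(z)=f_{k-1}(z)+E(z)\,\varepsilon_k(z^q),\qquad f=\lim_{k\to\infty}f_k .$$
All these functions are admissible, and $(S_a)$ is clear.

On $\overline{D_k}$, the corrections other than $\varepsilon_k$ add up to at most $\frac1{100}$ in modulus. Lemma 3.1 and $(E_2)$ therefore give
$$f(\gamma_k(\zeta))=h_k(\zeta)+b_k\zeta^{m_k}\big(1+\theta_k(\zeta)\big),\qquad|\theta_k(\zeta)|\le\tfrac1{50},\qquad|\zeta|\le7.\tag{4.1}$$
Since $|b_k|\le e^{-km_k}$, property $(S_c)$ follows.

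**The transition maps (property $(S_b)$).** Let $|\zeta|\le2$. We have $|h_k|\ge|b_k|3^{m_k}/C$, so (4.1) gives
$$f(\gamma_k(\zeta))=\psi_k(p_k(\zeta))(1+t),\qquad|t|\le C\,(2/3)^{m_k}\le e^{-k^4/3}.$$
The functions $f$ and $f_{k-1}$ have the same $j$-corrections for $j<k$. Now apply $(O_2)$ with $\xi=p_k(\zeta)$.

**Zeros (property $(S_d)$).** Choose $\zeta^*$ with $b_k(\zeta^*)^{m_k}=-\alpha_k$ and $|\arg\zeta^*|\le\pi/m_k$. By $(O_1)$, $\zeta^*=3+o(1)$. For $\zeta=\zeta^*e^{t/m_k}$ and $|t|\le1$, (4.1) gives
$$\Big|\frac{f(\gamma_k(\zeta))}{\alpha_k}-(1-e^t)\Big|\le\frac e{50}+o(1).$$
On the circle $|t|=1$ we have $|1-e^t|\ge1-e^{-1}$. Rouché's theorem provides the required zero.

**Singular values (property $(S_e)$).** We show that $f(z)\to0$ as $z\to\infty$ through critical points of $f$.

If $z^q\in D_k$ for some $k$, this follows from $(S_c)$ and the rotational symmetry of $f$. Suppose instead that $u=z^q$ lies in none of the disks $D_k$, and that $f'(z)=0\ne f(z)$. Then
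$$\Big|\frac{zE'(z)}{E(z)}\Big|=\Big|\frac{q\,u\varepsilon'(u)}{1+\varepsilon(u)}\Big|\le\frac14 .$$
By $(E_3)$, $|f(z)|\le2|E(z)|\to0$.

Thus only finitely many critical values lie outside any given neighbourhood of $0$. Since $f$ has finite order, it has finitely many finite asymptotic values. This proves $(S_e)$. ∎

## 5. Choosing the polynomials: the proofs of Theorems 1.1 and 1.2

The conclusions of Theorem 1.1 are invariant under affine conjugacy, and $k_0$ does not depend on $K$. We may therefore assume that $K=\gamma_{k_0}(K')$, where $K'\subset B(0,\frac12)$ is a full compact set.

Given a permitted sequence, write
$$\Theta_n=g_{n-1}\circ\dots\circ g_{k_0}=\gamma_n^{-1}\circ f^{N_n}\circ\gamma_{k_0},\qquad N_n=\sum_{k_0\le k<n}(\ell_k+1),$$
with $\Theta_{k_0}=\mathrm{id}$.

A *stage* consists of an initial segment $p_{k_0},\dots,p_{n-1}$ of a permitted sequence and an open neighbourhood $W$ of $K'$ with the following property. For **every** permitted continuation of the segment:

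- $\Theta_i(W)\subset\mathbb D$ for $k_0\le i\le n$;
- $\Theta_n$ is injective on $W$;
- $|\Theta_n|\le1-2^{2-n}$ on $W$.

The empty segment, with $n=k_0$ and $W=B(0,\frac12)$, is a stage.

**Lemma 5.1.** *Given a stage and $\delta>0$, there is a stage with a strictly longer segment, extending the given one, that has the following property. For every permitted continuation, each point of $\partial K'$ lies within distance $\delta$ of a point $\zeta$ such that some iterate of $f$ maps $\gamma_{k_0}(\zeta)$ to $0$.*

*Proof.* **A provisional continuation.** First continue the given segment by $p_i=\mathrm{id}$ for all $i\ge n$. We mark the resulting objects with an asterisk.

By $(S_b)$ and Cauchy's estimate, for $i\ge n$,
$$|g_i^*-\mathrm{id}|\le2^{-i}\quad\text{and}\quad|(g_i^*)'-1|\le2^{-i}\qquad\text{on }\mathbb D .$$
In particular, $g_i^*$ is injective on $\mathbb D$. It follows that the maps $\Theta_i^*$ are injective on $W$ and converge uniformly there to a map $\Theta^*$ with $|\Theta^*|\le1-2^{1-n}$. The derivative of $\Theta^*$ does not vanish, since $\prod_i(1-2^{-i})>0$. By Hurwitz's theorem, $\Theta^*$ is injective on $W$.

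**The polynomial.** Choose a finite set $Q\subset W\setminus K'$ such that every point of $\partial K'$ is within distance $\delta/2$ of $Q$. Choose a full compact neighbourhood $L\subset W\setminus Q$ of $K'$, and an open neighbourhood $W'$ of $K'$ with $\overline{W'}\subset\operatorname{int}L$.

Fullness is preserved by homeomorphisms, so $\Theta^*(L)\cup\Theta^*(Q)$ is full. By Runge's theorem and Lagrange interpolation, there is a polynomial $P$ such that

- $P=3$ on $\Theta^*(Q)$;
- $P$ is so close to the identity on $\Theta^*(L)$ that $P\circ\Theta^*$ is injective on a neighbourhood of $\overline{W'}$ and maps $\overline{W'}$ into $\mathbb D$.

**Inserting the polynomial.** For a large integer $k$, extend the given segment by
$$p_n=\dots=p_{k-1}=\mathrm{id},\qquad p_k=P .$$
This is permitted once $k\ge\max_{|\zeta|\le7}|P|$. Consider any permitted continuation of the extended segment, with associated function $f$. By $(S_b)$ we have $\Theta_i(W)\subset\mathbb D$ for $i\le k$. We claim that
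$$\Theta_k\to\Theta^*\quad\text{locally uniformly on }W\text{ as }k\to\infty,\tag{5.1}$$
uniformly over all continuations.

Indeed, by $(S_a)$, the functions $f$ and $f^*$ have the same corrections $\varepsilon_j$ and the same integers $\ell_j$ for $j<k$. By (3.1), $f\to f^*$ locally uniformly as $k\to\infty$, uniformly over all continuations. Hence $\Theta_i\to\Theta_i^*$ for each fixed $i\ge n$. On the other hand, for $n\le i\le k$, property $(S_b)$ gives
$$|\Theta_k-\Theta_i|\le2^{1-i}\quad\text{and}\quad|\Theta^*-\Theta_i^*|\le2^{1-i}\qquad\text{on }W .$$
Letting first $k\to\infty$ and then $i\to\infty$ proves (5.1).

By (5.1) and $(S_b)$, $\Theta_{k+1}=g_k\circ\Theta_k$ converges to $P\circ\Theta^*$ in the same sense. For large $k$, the map $\Theta_{k+1}$ is therefore injective on $W'$ and satisfies $|\Theta_{k+1}|\le1-2^{1-k}$ there. So the extended segment and $W'$ form a stage.

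Near each $a\in Q$, the function $P\circ\Theta^*$ is non-constant, and its value at $a$ is $3$. Recall from $(S_d)$ that $\zeta_{k+1}\to3$. By Rouché's theorem, for large $k$ there is a point $\zeta\in W$ with $|\zeta-a|<\delta/2$ and $\Theta_{k+1}(\zeta)=\zeta_{k+1}$. Then $f^{N_{k+1}+1}(\gamma_{k_0}(\zeta))=0$. ∎

**Proof of Theorem 1.1.** Apply Lemma 5.1 successively with $\delta=1,\frac12,\frac13,\dots$. This produces a permitted sequence that continues every one of the stages obtained. Let $f$ be the associated function.

Being admissible, $f$ is transcendental of order $\rho$ and has a repelling fixed point at $0$. Part 3 follows from $(S_e)$ and the growth estimate at the start of Section 3.

Every point of $\partial K$ is a limit of iterated preimages of the point $0\in J(f)$. Hence $\partial K\subset J(f)$.

By the definition of a stage, $f^{N_k}(K)\subset\gamma_k(\mathbb D)$ for every $k\ge k_0$. By $(S_b)$, $f^n(K)\subset\Sigma$ at all other times $n$. So the iterates, restricted to $K$, omit the open set $\mathbb D\setminus\overline\Sigma$. By Montel's theorem, $\operatorname{int}K\subset F(f)$. As $\partial K\subset J(f)$, each component of $\operatorname{int}K$ is a Fatou component.

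The map $f^{N_n}$ is injective on $K$ for arbitrarily large $n$, so every iterate is injective on $K$. The sets $\gamma_k(\mathbb D)$ are pairwise disjoint and disjoint from $\Sigma$. Thus the orbit of a point of $K$ visits $\gamma_k(\mathbb D)$ at time $N_k$ and at no other time. If $f^n(x)=f^m(y)$ with $x,y\in K$, comparing these visits for large $k$ gives $n=m$. This proves part 2.

In particular, the components of $\operatorname{int}K$ are wandering domains. They are oscillating, because on $K$ we have $f^{N_k}\to\infty$, while $f^{N_k+1}\to0$ by $(S_c)$. This proves part 1. ∎

**Proof of Theorem 1.2.** A function in $\mathcal B$ has no Fatou component on which the iterates tend to infinity [EL92, Theorem 1]. So (a) implies (b), by Proposition 2.1. If (b) holds, then $U$ is a component of the interior of a full compact set, and Theorem 1.1 gives (c). Trivially, (c) implies (a). ∎
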